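\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage,hyperref,enumerate}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\width}{wd}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\FVol}{FVol}
\DeclareMathOperator{\AW}{AW}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\id}{id}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
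\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Embedding into groups with Euclidean homological filling functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
What can be said about the subgroups of a group in which every loop bounds a surface of quadratic area? We show that this condition does not restrict them at all. Every finitely generated group embeds isometrically in a group of type $\FP_\infty$ whose homological filling functions are Euclidean in every dimension, with integral, rational and finite coefficients. If the first group is finitely presented, then the second is of type $\F_\infty$. In particular, a finitely presented group with quadratic homological Dehn function can have unsolvable word problem. This answers a question of Brady, Kropholler and Soroko.
\end{abstract}
\maketitle

\section{Introduction}
An upper bound on the Dehn function of a finitely presented group has strong algebraic consequences. A recursive bound is equivalent to the solvability of the word problem. A polynomial bound restricts the subgroups in a way that is completely understood: by a theorem of Birget, Ol'shanskii, Rips and Sapir \cite{BORS}, a finitely generated group embeds in a group with polynomial Dehn function if and only if its word problem is in NP.

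Much less is known about the meaning of a bound on the homological filling functions. Following Li and Manin \cite{LM}, we write $\FV^{n+1}_{H;R}$ for the function that measures the cost of filling $n$-cycles in a group $H$ by $(n+1)$-chains with coefficients in $R$. The function $\FV^2_{H;\Z}$, in which loops are filled by oriented surfaces instead of disks, is the \emph{homological Dehn function}. Abrams, Brady, Dani and Young \cite{ABDY} found a group in which it is at most $x^5$ while the Dehn function is at least exponential. Li and Manin built on that example to show that the filling functions depend on $R$ in every dimension.

How far apart can homological and homotopical fillings be? Brady, Kropholler and Soroko \cite{BKS} constructed groups of type $\FP_2$ with homological Dehn function $x^4$ and unsolvable word problem, but their groups are not finitely presented. They asked whether a finitely presented group whose homological Dehn function has a recursive upper bound must have solvable word problem.

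In this paper we show that the answer is no, even if all the homological filling functions satisfy the inequalities that hold in Euclidean space. In fact, those inequalities place no restriction on subgroups.
\begin{thmA}\label{A}
Let $\Gamma$ be a group with a finite generating set. There is a group $H$ of type $\FP_\infty$, obtained from $\Gamma$ by adding finitely many generators and relations, such that $\Gamma\to H$ is an isometric embedding for the word metrics and
\[\FV^{n+1}_{H;R}(x)\sim x^{\frac{n+1}{n}}\qquad\text{for every }n\geq1,\]
where $R$ is $\Z$, $\Q$, or any nonzero finite abelian group. If $\Gamma$ is finitely presented, then $H$ is of type $\F_\infty$.
\end{thmA}

\subsection{Why Euclidean filling functions?}
The bound $x^{(n+1)/n}$ is the one satisfied by CAT(0) groups \cite{Gro,Wen}. It is also the best possible in Theorem \ref{A}, since a group that contains an undistorted $\Z^{n+1}$ can satisfy no smaller one. Taking $\Gamma$ to be Higman's universal finitely presented group \cite{Hig} gives the following.
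\begin{cor}\label{cor:wp}
There is a group $H$ of type $\F_\infty$ which contains every finitely generated recursively presented group and satisfies $\FV^{n+1}_{H;R}(x)\sim x^{(n+1)/n}$ for all $n$ and $R$ as above. In particular, $H$ is finitely presented, has quadratic homological Dehn function, and has unsolvable word problem.
\end{cor}
Thus in the homological version of the theorem of \cite{BORS}, the class NP is replaced by the class of all recursively enumerable sets, and a quadratic bound is no more restrictive than no bound. The Dehn function of the group in Corollary \ref{cor:wp} has no recursive upper bound. On the other hand, its higher Dehn functions $\delta^n_H$ are Euclidean for $n\geq3$, since in that range they agree with $\FV^{n+1}_{H;\Z}$ \cite{ABDY}.

Theorem \ref{A} is also a sharp quantitative form of the higher-dimensional Higman embedding theorems. Leary \cite{Lea} embedded every countable group in a group of type $\FP_2$. Very recently, Bartholdi and Mikhailov \cite{BM} proved embedding theorems for types $\FP_n$ and $\F_n$, a preprint of OpenAI \cite{OAI} did so for type $\F_\infty$, and an appendix to \cite{BM} treats type $\FP_\infty$. Those theorems make no assertion about volumes of fillings or about distortion. We use an idea from their proofs, described below, but not the theorems themselves.

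Control of distortion gives a second application. Brady, Kropholler and Soroko also asked whether $x^\alpha$ is the homological Dehn function of a group of type $\FP_2$ for every real $\alpha\geq2$. To our knowledge, it was not known that uncountably many homological Dehn functions exist.
\begin{cor}\label{cor:spectrum}
For every real $\alpha>3$ there is a group of type $\FP_\infty$ whose homological Dehn function is equivalent to $x^\alpha$.
\end{cor}
Our argument does not reach the exponents between $2$ and $3$, and all our groups have infinite cohomological dimension.
\begin{question}
Can a group with a finite classifying space have quadratic homological Dehn function and unsolvable word problem?
\end{question}

\subsection{Proof methods}
Call a triple $(\alpha,\beta,\gamma)$ of endomorphisms of a group $G$ \emph{additive} if the images of $\alpha$ and $\beta$ commute elementwise and $\gamma(g)=\alpha(g)\beta(g)$ for all $g$. Call an endomorphism \emph{null} if, in the free abelian group on the set of endomorphisms, it is an integer combination of elements $\gamma-\alpha-\beta$ coming from additive triples. Additive triples go back to the mitotic groups of Baumslag, Dyer and Heller \cite{BDH}. The idea that the mapping torus of a null endomorphism has good finiteness properties is due to \cite{BM} and \cite{OAI}.

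That idea alone does not give efficient fillings. To move a cycle of diameter $d$ from the mapping torus into the base group, one applies the endomorphism about $d$ times, and this can enlarge the cycle exponentially. We avoid the problem by asking that the endomorphism $\phi$ also be a \emph{conjugacy idempotent}: for some $s\in G$, we have $\phi^2(g)=s\phi(g)s^{-1}$ for all $g$.
\begin{thmA}\label{B}
Let $G$ be a finitely generated group and let $\phi:G\to G$ be a null conjugacy idempotent. Then $H=\langle G,t\mid tgt^{-1}=\phi(g),\ g\in G\rangle$ is of type $\FP_\infty$, and
\[\FV^{n+1}_{H;R}(x)\preceq x^{\frac{n+1}{n}}\]
for every $n\geq1$, where $R$ is $\Z$, $\Q$, or a finite abelian group.
\end{thmA}
In Section \ref{S:emb} we find a null conjugacy idempotent of the full symmetric group of $\N$, and extract a finitely generated example containing $\Gamma$.

Theorem \ref{B} is proved in Section \ref{S:upper}. Conjugacy idempotents are governed by Thompson's group $F$ \cite{FH}. Using Guba's theorem that $F$ has quadratic Dehn function, we move a cycle into the base group at the cost of a Euclidean cone. We then show that an additive triple acts additively on cycles, up to a boundary of Euclidean size and a sum of cycles at a smaller scale. An induction on the scale, in the manner of Gromov \cite{Gro} and Wenger \cite{Wen}, finishes the proof. Section \ref{S:lower} contains the lower bound and the proofs of Theorem \ref{A} and Corollary \ref{cor:spectrum}.

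\section{Preliminaries}

\subsection{Definition of homological filling functions}
We write $f\preceq g$ if $f(x)\leq Cg(Cx+C)+Cx+C$ for some $C$ and all $x\geq 0$, and $f\sim g$ if $f\preceq g\preceq f$.

Let $H$ be a finitely generated group with a left-invariant word metric; $|h|$ denotes word length and $B(h,r)$ a closed ball. An \emph{$n$-model} for $H$ is an exact sequence
\[P_n\to\cdots\to P_0\to\Z\to0\]
in which the $P_i$ are finitely generated free $\Z H$-modules with chosen bases. The group is of type $\FP_n$ if it has an $n$-model, and of type $\FP_\infty$ if it has one for all $n$. A finitely presented group of type $\FP_\infty$ is of type $\F_\infty$, that is, it has a classifying space with finite skeleta \cite[VIII.7]{Bro}.

The elements $he$, with $h\in H$ and $e$ a basis element, are called \emph{cells}, and $he$ is \emph{located} at $h$. The \emph{support} of a chain $c\in P_i\otimes R$ is the set of locations of its cells. Its \emph{mass} $\|c\|$ is the sum of the norms of its coefficients. Here $\Z$ and $\Q$ carry the absolute value, and each nonzero element of a finite group has norm $1$. Given an $(n+1)$-model, set
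\[\FVol(z)=\inf\{\|b\|: b\in P_{n+1}\otimes R,\ \partial b=z\},\qquad \FV^{n+1}_{H;R}(x)=\sup_{\|z\|\leq x}\FVol(z).\]
The supremum is over $n$-cycles with coefficients in $R$, except that for $R=\Q$ it is over integral cycles. Any two models are related by equivariant chain maps and homotopies, so the $\sim$-class is independent of the model. Using the cellular chains of a free cocompact $H$-complex recovers the definition in \cite{LM}.

\subsection{Simplicial chains}\label{S:chains}
Most of our constructions are not equivariant, and take place in a larger complex. For a metric space $X$, let $C_*(X;R)$ be the oriented chain complex of the simplicial complex whose simplices are all nonempty finite subsets of $X$. We omit $R$ when $R=\Z$. Mass is defined as before, the support of a chain is the set of its vertices, and its \emph{mesh} is the largest diameter of one of its simplices. The augmentation $\eps$ is extended by zero to positive degrees, and a \emph{$0$-cycle} is a $0$-chain of augmentation zero. Any map $f$ of sets induces a chain map $f_\#$, which does not increase mass and kills the simplices on which $f$ is not injective. We use three standard operations.
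\begin{enumerate}[(a)]
\item \emph{Cones and prisms.} An $n$-cycle $z$ bounds its cone from any point, and the cone has mass at most $\|z\|$. Suppose that $f$ and $g$ are maps on $\supp z$ at distance at most $D$ from each other, and that $f$ sends each simplex of $z$ to a set of diameter at most $D$. Then $f_\#z-g_\#z$ bounds a prism of mass at most $(n+1)\|z\|$ and mesh at most $3D$, supported in the union of the two images.
\item \emph{Products.} Fix a total order on each set. We have the shuffle product $\times:C_*(X)\otimes C_*(Y)\to C_*(X\times Y)$ and the Alexander--Whitney map
\[\AW[x_0,\dots,x_n]=\sum_{k=0}^n[x_0,\dots,x_k]\otimes[x_k,\dots,x_n]\qquad(x_0<\dots<x_n).\]
Both are chain maps, and either one of the two factors may have coefficients in $R$. We have $(\eps\otimes1)\AW=(1\otimes\eps)\AW=\id$. The chain $a\times b$ projects to $\eps(b)a$ in $X$ and to $\eps(a)b$ in $Y$, and its mass is at most $2^{\dim a+\dim b}\|a\|\|b\|$.
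\item \emph{Slices.} Given $\tau:X\to\Z$, $i\in\Z$ and a $k$-chain $b$ with $k\geq1$, let $b|_{\leq i}$ consist of the terms of $b$ all of whose vertices satisfy $\tau\leq i$. Put
\[\langle b,i\rangle=\partial(b|_{\leq i})-(\partial b)|_{\leq i},\qquad\text{so that}\qquad\partial\langle b,i\rangle=-\langle\partial b,i\rangle.\]
The slice $\langle b,i\rangle$ is made of faces of those simplices of $b$ which meet both $\{\tau\leq i\}$ and $\{\tau>i\}$. Hence, if $\tau$ varies by at most $D$ on each simplex of $b$, then $\langle b,i\rangle$ is supported in $\{i-D\leq\tau\leq i\}$ and $\sum_i\|\langle b,i\rangle\|\leq(k+1)D\|b\|$.
\end{enumerate}
We write an element of $C_*(X)\otimes C_*(Y;R)$ as $w=\sum_\sigma\sigma\otimes w_\sigma$, with one term for each simplex $\sigma$ of $X$. Its mass \emph{at scale $r$} is
\[\|w\|_r=\sum_\sigma r^{\dim\sigma}\|w_\sigma\|.\]

\subsection{Thompson's group}\label{S:F}
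Let
\[F=\langle x_0,x_1,x_2,\ldots\mid x_ix_jx_i^{-1}=x_{j+1}\text{ for }i<j\rangle.\]
This group is finitely presented and is generated by $x_0$ and $x_1$. The shift $\sh(x_i)=x_{i+1}$ maps $F$ isomorphically onto $F_1=\langle x_1,x_2,\ldots\rangle$, and on $F_1$ it agrees with conjugation by $x_0$. In this way $F$ is an ascending HNN extension of $F_1$ with stable letter $x_0$; see \cite{BG}. We need two further facts.
\begin{thm}[Guba \cite{Guba}, Papasoglu \cite{Pap}]\label{thm:guba}
For any finite presentation of $F$, a loop of length $m$ bounds a van Kampen diagram of area $O(m^2)$ and diameter $O(m)$.
\end{thm}
The area bound is Guba's. Papasoglu showed that minimal diagrams over any group with quadratic Dehn function have linear diameter.
\begin{thm}[Burillo \cite{Bur}]\label{thm:burillo}
For every $n$, the group $F$ has an undistorted subgroup isomorphic to $\Z^n$.
\end{thm}

\subsection{Two general lemmas}
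The first lemma lets us pass between the two kinds of chains. A linear map between chain groups of $H$ is \emph{controlled} if for every $D$ there is a $C$ such that the image of each cell, or of each simplex of diameter at most $D$, has mass at most $C$ and is supported within distance $C$ of it.
\begin{lem}\label{lem:compare}
Let $P_*$ be an $n$-model for $H$. There are controlled augmentation-preserving chain maps $I:P_*\to C_*(H)$ and $J:C_{\leq n}(H)\to P_*$, a controlled homotopy $IJ\simeq\id$ defined in degrees $\leq n$, and a controlled homotopy $JI\simeq\id$ defined in degrees $<n$.
\end{lem}
\begin{proof}
First replace $C_*(H)$ by the standard free resolution, whose basis consists of all ordered tuples in $H$. The comparison theorem \cite[I.7]{Bro} gives equivariant maps and homotopies in the stated degrees. They are controlled, because in each degree there are finitely many orbits of cells and of tuples of bounded diameter. The projection from ordered to oriented chains has a section, given by the total order. This section is a homotopy inverse of the projection, and the homotopy can be built inductively by coning within the vertex set of each tuple, so it is controlled as well.
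\end{proof}

The second lemma cuts a cycle into pieces at scale $r$, and records how the pieces meet. Its proof uses the exponential random shifts of Miller, Peng, Vladu and Xu \cite{MPX,MPVX}.
\begin{lem}\label{lem:cut}
For all $n$ and $D$ there is a $C$ with the following property. Let $z\in C_n(X;R)$ be a cycle of mesh at most $D$ whose support $Z$ is covered by $N\geq2$ balls of radius $r\geq1$. Then there is an $n$-cycle $w\in C_*(Z)\otimes C_*(Z;R)$ such that:
\begin{enumerate}[(i)]
\item $(\eps\otimes1)w=z$, and every $w_\sigma$ has mesh at most $D$;
\item $\|w\|_r\leq C\|z\|$;
\item whenever $w_\sigma\neq0$, the set $\sigma\cup\supp w_\sigma$ has diameter at most $Cr\log N$, and at most $C$ if $r=1$.
\end{enumerate}
\end{lem}
\begin{proof}
We take $w=(\pi_\#\otimes1)\AW(z)$ for a suitable map $\pi:Z\to Z$. Then $w$ is a cycle satisfying (i). If $r=1$, we use $\pi=\id$.

Otherwise, choose $Q\subset Z$ with at most $N$ points so that every point of $Z$ is within $2r$ of $Q$. Let $(\xi_p)_{p\in Q}$ be independent exponential random variables of mean $r$, and let $\pi(x)$ be the point $p\in Q$ maximizing $\xi_p-\dist(x,p)$. With probability at least $3/4$, all the $\xi_p$ are at most $r\log(4N)$. In that case $\pi$ moves points by at most $2r+r\log(4N)$, and (iii) holds.

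Let $[x_0,\dots,x_k]$ have diameter at most $D$, and put $Y_p=\xi_p-\dist(x_0,p)$. If $p=\pi(x_i)$ for some $i$, then $Y_p\geq\max_qY_q-2D$. So $\pi_\#[x_0,\dots,x_k]=0$ unless the $k$ largest of the $Y_p$ are all within $2D$ of the next largest, which we call $Y$. Condition on which $k$ points give the largest values, and on all the remaining values. The $k$ largest values are then independent shifted exponential variables conditioned to exceed $Y$, and each is at most $Y+2D$ with probability at most $2D/r$. Therefore $\pi_\#[x_0,\dots,x_k]\neq0$ with probability at most $(2D/r)^k$.

It follows that the expectation of $\|w\|_r$ is at most $\sum_{k\leq n}(2D)^k\|z\|$. By Markov's inequality, (ii) holds with probability at least $1/2$, so some $\pi$ satisfies both (ii) and (iii).
\end{proof}

\section{The embedding}\label{S:emb}
In this section we embed a given finitely generated group isometrically in a group $H$ to which Theorem \ref{B} applies. For an endomorphism $\alpha$ and an element $a$ of a group, we write ${}^a\alpha$ for the \emph{conjugate} endomorphism $g\mapsto a\alpha(g)a^{-1}$.

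\subsection{A null conjugacy idempotent}
Let $\Omega=\Sym(\N)$. An endomorphism of $\Omega$ is an action of $\Omega$ on $\N$, and two endomorphisms are conjugate exactly when the actions are isomorphic. Let $\E$ be the set of endomorphisms $\alpha$ which contain the standard action, meaning that there is an injection $j:\N\to\N$ with $\alpha(g)\circ j=j\circ g$ for all $g$. This is a monoid containing the inner automorphisms. In the monoid ring $\Z\E$, let $\mathcal N$ be the additive span of the elements $\gamma-\alpha-\beta$, where $(\alpha,\beta,\gamma)$ runs over additive triples in $\E$. Composing an additive triple with a homomorphism on either side gives an additive triple, so $\mathcal N$ is a two-sided ideal.

The next lemma is a version of the argument with idempotents in characteristics $2$ and $3$ from \cite{OAI}.
\begin{lem}\label{lem:null}
Some element $\psi\in\E$ lies in $\mathcal N$.
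\end{lem}
\begin{proof}
It suffices to find, for each prime $p$, an element $\psi_p\in\E$ with $p\psi_p\in\mathcal N$. Indeed, the class of $\psi=\psi_2\psi_3$ in $\Z\E/\mathcal N$ is then killed by both $2$ and $3$.

Let $V$ be the permutation module $\mathbb F_p[\N]$, and identify the countable set $W=\bigoplus_{i\in\N}V$ with $\N$. For nonempty $X\subset\N$, let $\Omega$ act on $W$ through the summands indexed by $X$, fixing the other summands. This action belongs to $\E$; let $e_X$ be its class in $\Z\E/\mathcal N$. If $X$ and $X'$ are disjoint, then $e_{X\cup X'}=e_X+e_{X'}$. The group $\mathrm{GL}(W)\leq\Omega$ acts on $\Z\E/\mathcal N$ by conjugating endomorphisms.

Let $X_1,X_2,X_3$ be disjoint infinite sets and write $e_a=e_{X_a}$. Enumerating these sets identifies the three corresponding blocks of $W$. Let $E_{ab}\in\mathrm{GL}(W)$ be the elementary matrix that adds block $b$ to block $a$. It commutes with the action on $X_a\cup X_b$ and with the action on the third block $X_c$, so it fixes $e_a+e_b$ and $e_c$. Consider
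\[u=(E_{12}-1)e_1=-(E_{12}-1)e_2.\]
Both $E_{32}$ and $E_{13}$ commute with $E_{12}$. The first expression shows that $E_{32}$ fixes $u$, and the second shows that $E_{13}$ does. Hence $u$ is fixed by their commutator $E_{12}$, and
\[pu=(1+E_{12}+\dots+E_{12}^{p-1})u=(E_{12}^p-1)e_1=0.\]
So $E_{12}$ fixes $pe_1$ and $pe_2$, and by symmetry so does $E_{21}$. Since $E_{12}E_{21}^{-1}E_{12}$ sends $e_1$ to $e_2$, we get $pe_1=pe_2$.

Now partition $\N$ into four infinite sets $X,X',X'',X'''$. We have shown that $pe_{X\cup X'}=pe_{X''}=pe_{X'}$, and therefore $pe_X=0$.
\end{proof}

For a finite set $T\subset\N$ and a subgroup $L\leq\Sym(T)$, let $U(T,L)=\{g\in\Omega: gT=T,\ g|_T\in L\}$. There are countably many such subgroups, and each has countable index. By a theorem of Dixon, Neumann and Thomas \cite{DNT}, every subgroup of $\Omega$ of countable index lies between the pointwise and setwise stabilizers of a finite set, and so is one of the $U(T,L)$.

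\begin{lem}\label{lem:absorb}
There is a $\phi_\Omega\in\E$ such that $\phi_\Omega\alpha$ is conjugate to $\phi_\Omega$ for every $\alpha\in\E$.
\end{lem}
\begin{proof}
Let $\phi_\Omega$ be the action on the disjoint union of countably infinitely many copies of each $\Omega/U(T,L)$. It belongs to $\E$. By the theorem just quoted, it is characterized up to isomorphism as the countable $\Omega$-set in which each $\Omega/U(T,L)$ occurs infinitely often as an orbit. Let $\alpha\in\E$, with injection $j$. Then $\alpha^{-1}\bigl(U(jT,jLj^{-1})\bigr)=U(T,L)$. Thus every copy of $\Omega/U(jT,jLj^{-1})$ contains an orbit of $\phi_\Omega\alpha$ isomorphic to $\Omega/U(T,L)$, and $\phi_\Omega\alpha$ has the characterizing property.
\end{proof}

In particular, $\phi_\Omega^2={}^s\phi_\Omega$ for some $s\in\Omega$. Now write the element $\psi$ of Lemma \ref{lem:null} as a combination of additive triples in $\E$, and compose on the left with $\phi_\Omega$. Every endomorphism in the resulting identity has the form ${}^a\phi_\Omega$; choose one such $a$ for each of them. We obtain a finite set $A\subset\Omega$, which we enlarge to contain $s$, elements $e,a_i,b_i,c_i\in A$, and finitely many integers $m_i$ such that
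\begin{equation}\label{eq:certificate}
({}^{a_i}\phi_\Omega,{}^{b_i}\phi_\Omega,{}^{c_i}\phi_\Omega)\text{ is additive},\qquad [e]=\sum_im_i\bigl([c_i]-[a_i]-[b_i]\bigr)\text{ in }\Z^A.
\end{equation}
Let $\Lambda\leq\Omega$ be the countable group generated by $A$ and $\phi_\Omega(A)$.

\subsection{Constructing the groups $G$ and $H$}
Let $\Gamma$ be a group with a finite generating set $S$. We first place $\Gamma$ in general position with respect to $\Lambda$, by a diagonal argument of the kind used to construct oracles.
\begin{lem}\label{lem:generic}
There is an embedding $\Gamma\leq\Omega$ such that any equation
\[\phi_\Omega(g)=\lambda_m\phi_\Omega(y_m)\lambda_{m-1}\cdots\lambda_1\phi_\Omega(y_1)\lambda_0,\qquad g\in\Gamma,\quad y_i\in S^{\pm1},\quad\lambda_i\in\Lambda,\]
implies $m\geq|g|_S$.
\end{lem}
\begin{proof}
We build a bijection $\N\to\Gamma\times\N$, and let $\Gamma$ act by left multiplication on the first coordinate. At each stage, finitely many numbers have been \emph{placed} at distinct positions in $\Gamma\times\N$. There are countably many equations with $m<|g|_S$. We show that any one of them can be made false by placing finitely many more numbers. Alternating these steps with steps that ensure bijectivity proves the lemma.

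Let $j$ be an injection witnessing $\phi_\Omega\in\E$. The stabilizer of any $\nu\in\N$ under $\phi_\Omega$ contains the pointwise stabilizer of a finite set $T(\nu)$, so $\phi_\Omega(y)\nu$ depends only on the restriction of $y$ to $T(\nu)$.

Choose an empty orbit $O=\Gamma\times\{i\}$ and place a new number $k$ at $(1,i)$. We evaluate the right side of the equation on $j(k)$, one factor at a time. The $\lambda_i$ are fixed permutations. To apply $\phi_\Omega(y)$ to the current point $\nu$, first place every unplaced element of $T(\nu)$ outside $O$. Then, for each element of $T(\nu)$, consider the $y$-translate of its position, and put a new number there if it is vacant. This determines $\phi_\Omega(y)\nu$.

After $m$ steps the output is determined, and every occupied position $(h,i)$ in $O$ has $|h|_S\leq m$. So $(g,i)$ is vacant. Place there a new number $k'$ for which $j(k')$ is not the output. Since $\phi_\Omega(g)j(k)=j(k')$, the equation is false.
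\end{proof}

Fix this embedding. Let $Y=S\sqcup A$, let $Y'=\{y':y\in Y\}$ be a second copy of $Y$, and let $\widetilde G$ be the free group on $Y\sqcup Y'$. Define homomorphisms $\phi:\widetilde G\to\widetilde G$ and $\pi:\widetilde G\to\Omega$ by
\[\phi(y)=y',\quad\phi(y')=sy's^{-1},\qquad\pi(y)=y,\quad\pi(y')=\phi_\Omega(y).\]
Then $\pi\phi=\phi_\Omega\pi$. Let $\mathcal R\subset\widetilde G$ consist of defining relators for $\Gamma$ in the letters $S$, together with the relators that express the following finitely many relations, for all $v,w\in Y\sqcup Y'$ and all $i$:
\[\phi^2(v)=s\phi(v)s^{-1},\qquad[{}^{a_i}\phi(v),{}^{b_i}\phi(w)]=1,\qquad{}^{c_i}\phi(v)={}^{a_i}\phi(v)\cdot{}^{b_i}\phi(v).\]
We set
\[G=\langle Y\sqcup Y'\mid\mathcal R\cup\phi(\mathcal R)\rangle,\qquad H=\langle G,t\mid tvt^{-1}=\phi(v),\ v\in Y\sqcup Y'\rangle.\]

\subsection{Properties of $G$ and $H$}
\begin{prop}\label{prop:emb}
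The map $\phi$ descends to a null conjugacy idempotent of $G$. The group $H$ is obtained from $\Gamma$ by adding finitely many generators and relations, and $\Gamma\to H$ is an isometric embedding.
\end{prop}
\begin{proof}
Modulo $\mathcal R$, we have $\phi^2(v)=s\phi(v)s^{-1}$ for every $v\in\widetilde G$. Hence $\phi^2(\mathcal R)$ lies in the normal closure of $\mathcal R\cup\phi(\mathcal R)$, and $\phi$ descends to a conjugacy idempotent of $G$. The remaining relations say that the triples $({}^{a_i}\phi,{}^{b_i}\phi,{}^{c_i}\phi)$ are additive. By \eqref{eq:certificate}, ${}^e\phi$ is null, and therefore so is $\phi$. The second assertion holds because the relators $\phi(\mathcal R)$ are redundant in $H$.

The map $\pi$ kills $\mathcal R$, hence also $\phi(\mathcal R)$, so it descends to $G$. Since $\phi^2={}^s\phi$, there is a homomorphism
\begin{equation}\label{eq:Phi}
\Phi:H\to G,\qquad\Phi(g)=\phi(g)\text{ for }g\in G,\qquad\Phi(t)=s.
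\end{equation}
For $y\in S$, the composite $\pi\Phi$ sends $y$ to $\phi_\Omega(y)$ and $y'$ to $s\phi_\Omega(y)s^{-1}$. It sends every other generator of $H$ into $\Lambda$. So a word of length $m$ representing the image of $g\in\Gamma$ in $H$ yields an equation as in Lemma \ref{lem:generic} with at most $m$ factors $\phi_\Omega(y_i)$. Thus $|g|_H\geq|g|_S$, and the reverse inequality is clear.
\end{proof}

\section{Upper bound on homological filling functions}\label{S:upper}
In this section $G$, $\phi$, $s$ and $H$ are as in Theorem \ref{B}. Since $\FV^{n+1}_{H;\Q}\leq\FV^{n+1}_{H;\Z}$, we take $R$ to be $\Z$ or finite. The letter $C$ denotes constants, changing from line to line, which may depend on $H$, on the dimension, and on the parameters $D,\eta,\theta$ below. They never depend on a chain or on a scale.

The induction requires a statement that takes the diameter of a cycle into account. For $n\geq1$, $0<\eta<1/n$, and a nonzero $n$-cycle $z$, either simplicial or in a model, define its \emph{width} and its \emph{cost} by
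\[\width(z)=\min\bigl(1+\diam\supp z,\ \|z\|^{1/n}\bigr),\qquad\Psi_\eta(z)=\|z\|^{1+\eta}\width(z)^{1-n\eta}.\]
Note that $\width(z)\geq1$ and $\|z\|\leq\Psi_\eta(z)\leq\|z\|^{(n+1)/n}$.

\begin{thm}\label{thm:fill}
For every $n\geq1$, the group $H$ is of type $\FP_{n+1}$. Moreover, for all $D$ and all $0<\eta<1/n$ there is a $C$ such that every nonzero cycle $z\in C_n(H;R)$ of mesh at most $D$ bounds a chain $b$ of mesh at most $C$, with $\|b\|\leq C\Psi_\eta(z)$, which is supported within distance $C\width(z)$ of $\supp z$.
\end{thm}
Given an $n$-cycle $z$ in an $(n+1)$-model, we can fill $Iz$ by this theorem, apply $J$, and add the homotopy of Lemma \ref{lem:compare}. We find that
\begin{equation}\label{eq:euclid}
z\text{ bounds a chain of mass at most }C\|z\|^{\frac{n+1}n}\text{ supported within }C\|z\|^{\frac1n}\text{ of }\supp z.
\end{equation}
So Theorem \ref{thm:fill} implies Theorem \ref{B}.

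\subsection{Moving a cycle into the base group}
We use the same notation for $G$ and for its image in $H$, and generate $H$ by $t$ and a finite subset of $G$. Let $\chi:H\to\Z$ be the homomorphism with $\chi(t)=1$ and $\chi(G)=0$. Define $\Phi$ by \eqref{eq:Phi} and regard it as an endomorphism of $H$. Then $\Phi^2$ is null, because it factors as $H\to G\xrightarrow{\phi}G\to H$. Since $\Phi^2={}^t\Phi$, the endomorphism $\Phi$ is null as well.

An element $h$ with $|h|\leq j$ is a product of elements $t^igt^{-i}$, with $g\in G$ and $|i|\leq j$, followed by $t^{\chi(h)}$. Therefore
\begin{equation}\label{eq:intoG}
t^jht^{-j-\chi(h)}\in G\qquad\text{if }|h|\leq j.
\end{equation}
On $G$, the map $\Phi$ is conjugation by $t$. Applying it to \eqref{eq:intoG} and rearranging gives
\begin{equation}\label{eq:translate}
h\,t^{-j-\chi(h)-1}s^{j+\chi(h)}=t^{-j-1}s^j\,\Phi(h)\qquad\text{if }|h|\leq j.
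\end{equation}
This suggests deforming the identity to a translate of $\Phi$ by deforming the ray $(t^k)$ to the ray $(s^k)$. The deformation must respect the way these rays conjugate $G$, so we carry it out in
\[\Sigma=\{(k,q)\in\Z\times H: t^{-k}q\text{ centralizes }G\},\]
with the metric induced from $\Z\times H$. We call $k$ the \emph{height}.

\begin{lem}\label{lem:disk}
For every integer $m\geq1$ there is a chain $\Delta\in C_2(\Sigma)$ of mesh at most $C$ and mass at most $Cm^2$, supported within $Cm$ of $(1,t)$, such that $\partial\Delta=\pi_0-\pi_1+\pi_2$. Here $\pi_0$ and $\pi_1$ are the edge paths through the points
\[(k+1,\,t^{k+1})\qquad\text{and}\qquad(k+1,\,t^{-1}s^kt^2),\qquad0\leq k\leq m,\]
respectively, and $\pi_2$ is supported at height $m+1$.
\end{lem}
\begin{proof}
Put $\iota(x_0)=t^{-1}$, and $\iota(x_i)=t^{-i-1}st^i$ for $i\geq1$. The element $\iota(x_1)=t^{-2}st$ centralizes $G$, because $\phi^2={}^s\phi$. So for $j\geq1$, the element $\iota(x_j)$ centralizes $t^{1-j}Gt^{j-1}$, a group which contains $G$ and contains $t^{-i}st^i$ for $i<j$. It follows that $\iota(x_i)\iota(x_j)\iota(x_i)^{-1}=t^{-1}\iota(x_j)t=\iota(x_{j+1})$ for $i<j$. Thus $\iota$ defines a homomorphism $F\to H$, and $\iota(F_1)$ centralizes $G$.

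In the Bass--Serre tree of $F$, the vertices $x_0^{-k}F_1$, $k\in\Z$, form a line. Given $f\in F$, let $x_0^{-k}F_1$ be the vertex of this line nearest to $fF_1$, and define
\[\rho(f)=\bigl(k+1,\ t^{k+1}\iota(\sh(x_0^kf))\bigr)\in\Sigma.\]
If $f\in x_0^{-k}F_1$, then $\sh(x_0^kf)=x_0^{k+1}fx_0^{-1}$, so
\begin{equation}\label{eq:online}
\rho(f)=(k+1,\ \iota(f)t).
\end{equation}
The map $\rho$ is Lipschitz. Indeed, suppose that $f'=fx_0$ or $f'=fx_1$. If $f$ and $f'$ give the same $k$, then their images are at bounded distance because $\iota\circ\sh$ is a homomorphism. If not, then $fF_1$ and $f'F_1$ are adjacent vertices of the line, and \eqref{eq:online} applies to both.

Let $c_k=x_0^k(x_0^{-1}x_1)^k$. Since $c_{k+1}=x_0c_kx_0^{-1}x_1$, induction gives $c_k\in F_1$ and
\[c_{k+1}=\sh(c_k)x_1=x_1^k(x_1^{-1}x_2)^kx_1.\]
Use the generators $x_0,x_1,x_2,x_0^{-1}x_1$ for $F$. Consider the loop which runs from $1$ to $x_0^{-m}$ through the points $x_0^{-k}$, then follows this word for $c_m$ inside $x_0^{-m}F_1$, and returns to $1$ through the points $(x_0^{-1}x_1)^k\in x_0^{-k}F_1$. It has length at most $5m$. Fill it using Theorem \ref{thm:guba}, triangulate the faces of the diagram, and let $\Delta$ be the image under $\rho$. Since $\iota(x_0^{-1}x_1)=t^{-1}st$, formula \eqref{eq:online} gives the stated boundary.
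\end{proof}

\begin{prop}\label{prop:push}
Let $n,d\geq1$, and let $z\in C_n(H;R)$ be a cycle of mesh at most $D$ supported in $B(1,d)$. Then there is a $g\in B(1,Cd)$ such that $z-g\Phi_\#z$ bounds a chain of mesh at most $C$ and mass at most $Cd\|z\|$ which is supported in $B(1,Cd)$.
\end{prop}
\begin{proof}
We may assume that $d$ and $D$ are integers. Apply Lemma \ref{lem:disk} with $m=3d$, and slice chains in $H\times\Sigma$ by the function $\tau(h,k,q)=k-\chi(h)$. The chain $z\times\Delta$ has mass at most $Cd^2\|z\|$, so there is an $i$ with $d<i\leq2d$ for which $b=\langle z\times\Delta,i\rangle$ has mass at most $Cd\|z\|$. Put $z_\nu=(-1)^n\langle z\times\pi_\nu,i\rangle$ for $\nu=0,1$. These chains also have mass at most $Cd\|z\|$.

For $h\in\supp z$ we have $\tau\leq i$ at height $1$ and $\tau>i$ at height $m+1$. Hence $\partial b=z_1-z_0$ and
\[z_\nu=z\times[(1,t)]+(-1)^n\partial\bigl((z\times\pi_\nu)|_{\leq i}\bigr).\]
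The projection $p:H\times\Sigma\to H$ kills every simplex of $z\times\pi_\nu$. So $z_\nu$ is a cycle with $p_\#z_\nu=z$.

Put $j=i+D$ and $g=t^{-j-1}s^j$, and define $\Xi:H\times\Sigma\to H$ by
\[\Xi(h,k,q)=h\,t^{-j-\chi(h)}q.\]
This map sends the vertices of $b$, $z_0$ and $z_1$ into $B(1,Cd)$. At each such vertex the integer $a=j+\chi(h)-k$ satisfies $D\leq a\leq C$.

We claim that $\Xi_\#b$ has bounded mesh. Let $(h,k,q)$ and $(hy,k',q')$ be vertices of one simplex of $b$, so that $|y|\leq D\leq a$ and $|q^{-1}q'|\leq C$. Write $q=t^kc$, where $c$ centralizes $G$. Then
\[\Xi(h,k,q)^{-1}\,\Xi(hy,k',q')=c^{-1}\bigl(t^ayt^{-a-\chi(y)}\bigr)c\cdot q^{-1}q'.\]
The element in parentheses has bounded length, and by \eqref{eq:intoG} it commutes with $c$. This proves the claim.

On the support of $z_0$ we have $\Xi(h,k,q)=ht^{-a}$. On the support of $z_1$, formula \eqref{eq:translate} gives
\[\Xi(h,k,q)=h\,t^{-j-\chi(h)-1}s^{k-1}t^2=g\Phi(h)s^{-a-1}t^2.\]
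So $\Xi$ is at bounded distance from $p$ on the first set, and from $g\Phi\circ p$ on the second. We obtain prisms from $z$ to $\Xi_\#z_0$ and from $\Xi_\#z_1$ to $g\Phi_\#z$. Together with $\Xi_\#b$, they form the required chain.
\end{proof}

\subsection{Filling up to smaller cycles}
For the rest of the section we fix $n\geq1$ and assume that Theorem \ref{thm:fill} holds in all smaller dimensions, for all $R$. In particular, $H$ has an $n$-model $P_*$; for $n=1$ this is just finite generation. The inductive hypothesis has the following consequence for every $\theta>0$.
\begin{itemize}
\item[$(*)$] Let $0\leq k<n$ and $\ell,L\geq1$. A $k$-cycle $y$ of mesh at most $D$ and mass at most $L\ell^k$, supported in a ball of radius $\ell$, bounds a chain of mesh at most $C$ and mass at most $CL^\theta\ell\|y\|$, supported in the concentric ball of radius $C\ell$.
\end{itemize}
For $k\geq1$ this holds because $\Psi_\eta(y)\leq3L^\eta\ell\|y\|$ and we can take $\eta\leq\theta$. For $k=0$, join each point of $y$ to the center of the ball by a geodesic.

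Applying $(*)$ one simplex at a time, by induction on dimension, we obtain an integral chain map
\[f:C_{\leq n}(H)\to C_{\leq n}(H)\]
which is the identity on vertices. For each simplex $\sigma$ of positive dimension, $f\sigma$ has mesh at most $C$ and mass at most $C(\diam\sigma)^{\dim\sigma}$, and is supported within $C\diam\sigma$ of $\sigma$.

The next lemma is a criterion for a cycle to be a sum of cycles of small diameter.
\begin{lem}\label{lem:local}
Let $\theta>0$ and $\ell,L\geq1$, and let $\gamma:Z\to H$ be a map from a finite set. Let $v\in C_*(Z)\otimes C_*(H;R)$ be an $n$-cycle with $(1\otimes\eps)v=0$ and $\|v\|_\ell\leq L\ell^n$. Suppose that each $v_\sigma$ has mesh at most $D$ and is supported in $B(\gamma(p),\ell)$ for every vertex $p$ of $\sigma$. Then
\[(\eps\otimes1)v=\sum_{p\in Z}y_p,\qquad\sum_p\|y_p\|\leq CL^\theta\|v\|_\ell,\]
where $y_p$ is a cycle of mesh at most $C$ supported in $B(\gamma(p),C\ell)$.
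\end{lem}
\begin{proof}
Let $k$ be the largest dimension of a simplex $\sigma$ with $v_\sigma\neq0$, and suppose that $k\geq1$. For each $k$-simplex $\sigma$, the chain $v_\sigma$ is an $(n-k)$-cycle. This follows from $\partial v=0$ when $k<n$, and from $(1\otimes\eps)v=0$ when $k=n$. Its mass is at most $L\ell^{n-k}$. Let $b_\sigma$ be the filling given by $(*)$ with a small exponent $\theta'$, and replace $v$ by
\[v'=v-(-1)^k\,\partial\sum_{\dim\sigma=k}\sigma\otimes b_\sigma.\]
This removes the terms $\sigma\otimes v_\sigma$ with $\dim\sigma=k$, adds the terms $\pm\partial\sigma\otimes b_\sigma$, and does not change $(\eps\otimes1)v$. Moreover $\|v'\|_\ell\leq CL^{\theta'}\|v\|_\ell$, and $v'$ satisfies the hypotheses with $D,\ell,L$ replaced by $C,C\ell,CL^{1+\theta'}$.

After at most $n$ steps we reach a cycle of the form $\sum_p[p]\otimes y_p$, in which each $y_p$ must be a cycle. The mass at scale $\ell$ has grown by a factor of at most $CL^{(1+\theta')^n-1}$, so it suffices to choose $\theta'$ with $(1+\theta')^n-1\leq\theta$.
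\end{proof}

We can now use the fact that $\Phi$ is null.
\begin{prop}\label{prop:step}
Let $\theta>0$, $1\leq r\leq d$ and $N\geq2$. Let $z\in C_n(H;R)$ be a cycle of mesh at most $D$ and mass at most $Nr^n$, whose support has diameter at most $d$ and is covered by $N$ balls of radius $r$. Then $z=\partial b+\sum_iy_i$, where the $y_i$ are cycles and
\[\|b\|\leq C(d/r)^nd\|z\|,\qquad\sum_i\|y_i\|\leq CN^\theta\|z\|,\qquad\diam\supp y_i\leq Cr\log N.\]
All these chains have mesh at most $C$ and are supported within $Cd$ of $\supp z$. If $r=1$, then we can take $\diam\supp y_i\leq C$.
\end{prop}
\begin{proof}
Translate $z$ so that $Z=\supp z$ contains $1$. Write $z'\approx z''$ if $z'-z''$ has a decomposition $\partial b+\sum y_i$ satisfying all the bounds in the statement. We will show that
\begin{equation}\label{eq:additive}
\gamma_\#z\approx\alpha_\#z+\beta_\#z
\end{equation}
for each additive triple $(\alpha,\beta,\gamma)$ of endomorphisms of $H$, with constants depending on the triple. Since $\Phi$ is a fixed combination of finitely many such triples, this gives $\Phi_\#z\approx0$. Proposition \ref{prop:push} then gives $z\approx g\Phi_\#z\approx0$, as required.

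Let $w$ be the cycle provided by Lemma \ref{lem:cut}, and put $\bar z=(1\otimes\eps)w$. Let $\ell$ be the smaller of $d$ and the diameter bound in part (iii) of that lemma; we may assume that $\ell\geq r$. The map $\mu(h,h')=\alpha(h)\beta(h')$ is a homomorphism $H\times H\to H$, and hence is Lipschitz. Define a chain map
\[\Pi:C_{\leq n}(H)\otimes C_*(H;R)\to C_*(H;R),\qquad\Pi(\sigma\otimes c)=\mu_\#(f\sigma\times c).\]
We compare both sides of \eqref{eq:additive} with $\Pi(w)$.

\subsubsection*{The diagonal}
Consider the cycle
\[v=(1\otimes\gamma_\#)w-(1\otimes\Pi)(\AW\otimes1)w\ \in\ C_*(Z)\otimes C_*(H;R).\]
It satisfies $(1\otimes\eps)v=\bar z-\bar z=0$ and $(\eps\otimes1)v=\gamma_\#z-\Pi(w)$. It is a sum of terms $\sigma\otimes\gamma_\#w_\sigma$ and $-\sigma'\otimes\mu_\#(f\sigma''\times w_\sigma)$, where $\sigma'$ and $\sigma''$ are faces of $\sigma$ whose dimensions add up to $\dim\sigma$. In each term the second factor has bounded mesh, and it is supported within $C\ell$ of $\mu(p,p)=\gamma(p)$ for every vertex $p$ of $\sigma$. Since $\|f\sigma''\|\leq C\ell^{\dim\sigma''}$, we have
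\[\|v\|_\ell\leq C\|w\|_\ell\leq C(\ell/r)^n\|z\|\leq CN\ell^n.\]
Apply Lemma \ref{lem:local} at scale $C\ell$, with $L=CN$ and exponent $\theta/2$. As $(\ell/r)^n\leq CN^{\theta/2}$, it gives
\begin{equation}\label{eq:diag}
\gamma_\#z\approx\Pi(w).
\end{equation}
The same argument applies to the additive triple $(\alpha,1,\alpha)$, where $1$ is the trivial endomorphism. For that triple $\mu$ factors through the first projection, and we obtain
\begin{equation}\label{eq:first}
\alpha_\#z\approx\alpha_\#f\bar z=\Pi(\bar z\otimes[1]).
\end{equation}

\subsubsection*{The mixed terms}
For each $n$-simplex $\sigma$, join the points of the $0$-chain $w_\sigma$ to $1$ by geodesics. This gives a chain $b_\sigma$ of mass at most $d\|w_\sigma\|$ with $\partial b_\sigma=w_\sigma-\eps(w_\sigma)[1]$. Put
\[e_1=(-1)^n\sum_{\dim\sigma=n}\sigma\otimes b_\sigma,\qquad w'=w-\bar z\otimes[1]-\partial e_1.\]
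Then $w'$ is a cycle in $C_{\leq n-1}(Z)\otimes C_*(H;R)$, with $(\eps\otimes1)w'=z$ and $\|w'\|_d\leq C\|w\|_d$. Coning off the first factor of $w'$ from the vertex $1$ gives a chain $e_2\in C_{\leq n}(Z)\otimes C_*(H;R)$ with $\partial e_2=w'-[1]\otimes z$. So $e=e_1+e_2$ lies in the domain of $\Pi$, and
\[\partial e=w-\bar z\otimes[1]-[1]\otimes z,\qquad\|e\|_d\leq Cd\|w\|_d\leq C(d/r)^nd\|z\|.\]
The chain $\Pi(e)$ has bounded mesh, is supported in $B(1,Cd)$, and has mass at most $C\|e\|_d$. Since $\Pi([1]\otimes z)=\beta_\#z$, we conclude that $\Pi(w)\approx\Pi(\bar z\otimes[1])+\beta_\#z$. Together with \eqref{eq:diag} and \eqref{eq:first}, this proves \eqref{eq:additive}.
\end{proof}

\subsection{Removing the thin part of a cycle}
Proposition \ref{prop:step} is efficient only when $N$ is comparable to $\|z\|/r^n$. We arrange this by the cutting argument of \cite{Gro,Wen}, adding a weight to keep the pieces near the original cycle.
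\begin{lem}\label{lem:thin}
There is a $C_0\geq2$ with the following property. Let $r\geq1$, let $z\in P_n\otimes R$ be a cycle of mass $M\geq r^n$, and put $N=C_0M/r^n$. Then $z$ is a sum of cycles $z'+\sum_iy_i$, all supported within $Cr\log N$ of $\supp z$, such that:
\begin{enumerate}[(i)]
\item $\|z'\|\leq M$, and $\supp z'$ is covered by at most $N$ balls of radius $2r$;
\item $\|y_i\|\leq r^n$ for each $i$, and $\sum_i\|y_i\|\leq3M$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $0<c\leq2^{-n}$ be a small constant; in the next two paragraphs $C$ does not depend on $c$. Give $h\in H$ the weight $\omega(h)=2^{\lfloor\dist(h,\supp z)/r\rfloor}$. Let $W$ denote mass in which each cell is counted with the weight of its location. Thus $W$ is integer-valued, $W(z)=M$, and $\omega$ varies by a factor of at most $16$ on a ball of radius $2r$.

Let $z'$ be any cycle and let $x\in\supp z'$. Write $V(\rho)$ for the mass of the part of $z'$ located in $B(x,\rho)$, and call $x$ \emph{thin} if $V(r)<cr^n$. Suppose that $x$ is thin. For $1\leq\rho<2$ we have $V(\rho)\geq1\geq c\rho^n$. So by repeatedly halving $r$, we find $\rho\in[1,r/2]$ with
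\[V(\rho)\geq c\rho^n,\qquad V(2\rho)<c(2\rho)^n.\]
Let $a_j$ be the part of $z'$ located in $B(x,j)$. Since $z'$ is a cycle, $\|\partial a_j\|\leq C(V(j)-V(j-C))$. Averaging over the integers $j\in[\rho,2\rho]$, we find $a=a_j$ with $\|\partial a\|\leq Cc\rho^{n-1}$. Note that $c\rho^n\leq\|a\|<cr^n$.

If $n=1$ and $c$ is small, then $\partial a=0$, and we put $a'=0$. If $n\geq2$, then \eqref{eq:euclid} in dimension $n-1$ gives a filling $a'$ of $\partial a$ of mass at most $Cc^{n/(n-1)}\rho^n$, supported within $Cc^{1/(n-1)}\rho$ of $B(x,2\rho)$. In either case, for small $c$, the cycle $y=a-a'$ is supported in $B(x,2r)$ and $\|a'\|\leq\|a\|/32$. Hence $\|y\|\leq r^n$ and $W(a')\leq W(a)/2$, so that
\[W(z'-y)\leq W(z')-\tfrac12W(a)\leq W(z')-\tfrac13W(y).\]

Start with $z'=z$, and subtract such cycles $y$ as long as there is a thin point. The process stops because $W(z')$ strictly decreases. We obtain $z=z'+\sum y_i$ with $W(z')+\frac13\sum W(y_i)\leq M$, where $z'$ has no thin point. Take $C_0=48/c$. A subset of $\supp z'$ whose points are more than $2r$ apart has at most $M/(cr^n)$ elements. This gives (i), and (ii) holds by construction.

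It remains to control the supports. For $x\in\supp z'$ we have $\frac12\omega(x)cr^n\leq W(z')\leq M$, so $z'$ is supported in $\{\omega\leq N\}$. Consider those $y_i$ which are not supported in this set. On their supports $\omega>N/16$, so their total mass is at most $48M/N\leq r^n$. Replace them by their sum, which preserves (ii). This sum is supported in $\{\omega\leq N\}$, because $z$ and all the other summands are. Finally, $\{\omega\leq N\}$ lies within $r(1+\log_2N)$ of $\supp z$.
\end{proof}

\subsection{Induction on the width}
Fix $0<\eta<1/n$ and write $\Psi=\Psi_\eta$. Let $I$ and $J$ be the maps of Lemma \ref{lem:compare} for $P_*$.
\begin{lem}\label{lem:reduce}
There is a $K$ such that for every nonzero cycle $z\in P_n\otimes R$ we can write
\[Iz=\partial b+\sum_iIz_i,\qquad\|b\|\leq K\Psi(z),\qquad\sum_i\Psi(z_i)\leq\tfrac12\Psi(z),\qquad\width(z_i)\leq\tfrac12\width(z).\]
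Here $b$ has mesh at most $K$, the $z_i$ are nonzero cycles in $P_n\otimes R$, and $b$ and the $z_i$ are supported within $K\width(z)$ of $\supp z$.
\end{lem}
\begin{proof}
Put $M=\|z\|$, $d=\width(z)$ and $u=M/d^n\geq1$. Then $\Psi(z)=u^\eta dM$, and either $\diam\supp z\leq d$ or $u=1$. Let $0<\lambda_0\leq1/2$ be a constant, to be chosen at the end. Constants denoted $K$ may depend on $\lambda_0$, and constants denoted $C$ do not. Set
\[\lambda=\lambda_0u^{-\eta/n},\qquad r=\lambda d,\qquad\text{so that}\qquad\lambda^{-n}dM\leq K\Psi(z).\]
The \emph{components} of a simplicial cycle are its restrictions to the connected components of the union of its simplices; they are cycles.

Suppose first that $r<1$, that is, $d<1/\lambda$. If $u=1$, then $M\leq\lambda_0^{-n}$. So the components of $Iz$ have diameter at most $K$, and we cone them off. Otherwise $\diam\supp z\leq d$. Apply Proposition \ref{prop:step} to $Iz$ with radius $1$, diameter $Cd$, $N=CM$ and $\theta=\eta$, and cone off the resulting cycles of bounded diameter. This fills $Iz$ with mass at most $Cd^{n+1}M+CM^{1+\eta}\leq K\Psi(z)$. In both cases no $z_i$ are needed.

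Now suppose that $r\geq1$. Write $z=z'+\sum y_i$ as in Lemma \ref{lem:thin}. With $m=n+n/\eta$, we have
\[N=C_0u\lambda^{-n}\leq C_0\lambda^{-m},\qquad r\log N\leq C\lambda^{1/2}d.\]
Each component of $Iz'$ has mass at most $CM$ and is covered by at most $N$ balls of radius $Cr$. Its diameter is at most $Kd$. Indeed, if $\diam\supp z\leq d$ this follows from the control on supports; if $u=1$, then $N\leq K$, and a component has diameter at most $CNr$ because it is connected.

Apply Proposition \ref{prop:step} to each component, with radius $Cr$, diameter $Kd$, and $\theta=(1-n\eta)/(8m)$. Summing, we get
\[Iz'=\partial b'+\sum_iy_i',\qquad\|b'\|\leq K\lambda^{-n}dM\leq K\Psi(z),\]
where the $y_i'$ have diameter at most $C\lambda^{1/2}d$ and total mass at most $C\lambda^{-m\theta}M$. The homotopy of Lemma \ref{lem:compare} replaces each $y_i'$ by $IJy_i'$, and adds to $b'$ a chain of mass at most $C\lambda^{-m\theta}M\leq K\Psi(z)$. Let $b$ be the result, and let the $z_i$ be the nonzero cycles among the $y_i$ and the $Jy_i'$. All these chains are supported within $Kd$ of $\supp z$.

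The $z_i$ have width at most $C\lambda^{1/2}d$ and total mass at most $C\lambda^{-m\theta}M$. Therefore
\[\sum_i\Psi(z_i)\leq C\bigl(\lambda^{-m\theta}M\bigr)^{1+\eta}\bigl(\lambda^{1/2}d\bigr)^{1-n\eta}\leq C\lambda^{(1-n\eta)/4}\,\Psi(z).\]
Since $\lambda\leq\lambda_0$, a small enough $\lambda_0$ gives both factors of $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
Let $z\in P_n\otimes R$ be a nonzero cycle. Apply Lemma \ref{lem:reduce} to $z$, then to each $z_i$, and so on. This stops because nonzero cycles have width at least $1$. Summing geometric series, we find that $Iz$ bounds a chain $b$ of mesh at most $K$ and mass at most $2K\Psi(z)$, supported within $2K\width(z)$ of $\supp z$.

If $z$ is instead a simplicial cycle of mesh at most $D$, then the mass and width of $Jz$ are at most $C$ times those of $z$. We fill $IJz$ as above, and fill $z-IJz$ by the controlled homotopy. This gives the required chain.

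It remains to show that $H$ is of type $\FP_{n+1}$. Take $R=\Z$, and let $T$ be the controlled homotopy with $\id-JI=\partial T+T\partial$ in degrees below $n$. For each $n$-cell $e$, the chain $e-JIe-T\partial e$ is a cycle, and for each cycle $z\in P_n$ the difference $z-JIz$ is a combination of these. Also, $JIz=J\partial b$ is a combination of cycles $J\partial\sigma$ with $\diam\sigma\leq K$. So the kernel of $P_n\to P_{n-1}$ is generated by cycles of bounded mass and diameter. There are finitely many of these up to translation, so $P_*$ extends to an $(n+1)$-model.
\end{proof}

\section{Lower bounds and applications}\label{S:lower}

\subsection{Lower bound on homological filling functions}
The following observation is standard.
\begin{lem}\label{lem:lower}
If $H$ is of type $\FP_{n+1}$ and has an undistorted subgroup $\Z^{n+1}$, then $\FV^{n+1}_{H;R}(x)\succeq x^{(n+1)/n}$ when $R$ is $\Z$, $\Q$, or a nonzero finite abelian group.
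\end{lem}
\begin{proof}
The coordinate functions on $\Z^{n+1}$ are Lipschitz for the metric of $H$, so they extend to a Lipschitz map $p:H\to\mathbb R^{n+1}$. Let $z$ be the boundary of the standard triangulation of the cube $[0,m]^{n+1}$, with a coefficient of norm $1$, viewed as a simplicial cycle in $H$. Then $\|Jz\|\leq Cm^n$. If $Jz=\partial b$, then by Lemma \ref{lem:compare}, $z$ bounds a simplicial chain $b'$ of bounded mesh with $\|b'\|\leq C(\|b\|+m^n)$. Extend $p$ affinely over the simplices of $b'$. The image covers almost every point of the cube with a total coefficient of norm $1$, and each simplex covers a bounded volume. Hence $\|b'\|\geq m^{n+1}/C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The group $\Gamma\times F$ contains $\Gamma$ isometrically, and is obtained from it by adding finitely many generators and relations. Apply Proposition \ref{prop:emb} to $\Gamma\times F$. By Theorem \ref{B}, the resulting group $H$ is of type $\FP_\infty$ and satisfies the upper bounds. The lower bounds follow from Theorem \ref{thm:burillo} and Lemma \ref{lem:lower}. If $\Gamma$ is finitely presented, then so is $H$, and hence $H$ is of type $\F_\infty$.
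\end{proof}

\subsection{Real exponents}
We use a theorem of Ol'shanskii \cite{Ol}. Let $\ell$ be a nonnegative integer-valued function on a countable group which is symmetric and subadditive, vanishes exactly at the identity, and has sublevel sets of at most exponential size. Then the group embeds in a finitely generated group in such a way that word length agrees with $\ell$ up to multiplicative constants.

\begin{proof}[Proof of Corollary \ref{cor:spectrum}]
Put $\beta=\alpha-1>2$. Apply Ol'shanskii's theorem to $\Z$ with $\ell(k)=\lceil|k|^{1/\beta}\rceil$, and then apply Theorem \ref{A}. We obtain a group $H$ of type $\FP_\infty$ with quadratic homological Dehn function, and an element $a\in H$ such that $|a^k|$ is comparable to $|k|^{1/\beta}$. Let
\[H'=\langle H,y\mid[a,y]=1\rangle.\]
As an HNN extension of $H$ over $\Z$, this group is of type $\FP_\infty$.

Include $a$ among the generators of $H$. Since $H$ is of type $\FP_2$, attaching finitely many free orbits of $2$-cells to its Cayley graph gives a complex with trivial $H_1$. Attach the same cells to the Cayley graph of $H'$, together with the squares $[a,y]$. We estimate filling volumes of loops in this complex. The upper bound will show in particular that its cellular chains form a $2$-model.

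Choose a geodesic word $w_k$ in $H$ for $a^k$, and put $A(k)=\FVol(w_ka^{-k})$. For $k\geq2$, the quadratic inequality in $H$ gives
\[A(k)\leq A(\lfloor k/2\rfloor)+A(\lceil k/2\rceil)+Ck^{2/\beta}.\]
Since $2/\beta<1$, it follows that $A(k)\leq C|k|$; negative $k$ is treated in the same way.

Consider a word of length at most $x$ which is trivial in $H'$. If it involves $y$, then by Britton's lemma it has a subword $y^{\pm1}vy^{\mp1}$, where $v$ is a word in the generators of $H$ representing some $a^k$. We have $|k|\leq Cx^\beta$. Replacing this subword by $v$ costs at most $2\FVol(va^{-k})+|k|\leq Cx^2+C|k|\leq Cx^\beta$. After at most $x/2$ such steps we have a loop in $H$ of length at most $x$. So the original loop has filling volume at most $Cx^\alpha$. Every $1$-cycle is a sum of loops whose lengths add up to its mass, and therefore $\FV^2_{H';\Z}(x)\preceq x^\alpha$.

For the lower bound, let $k\geq1$ and $m=|w_k|$, and consider the loop $[w_k,y^m]$, of length $4m$. The squares $[a,y]$ form bi-infinite strips, and each $y$-edge lies on just two $2$-cells, which are consecutive squares of one strip. The loop crosses $m$ distinct strips twice each, at $y$-edges that are $k$ squares apart. Any filling must contain all the squares in between. Its mass is thus at least $mk\geq m^\alpha/C$, and $\FV^2_{H';\Z}(x)\succeq x^\alpha$.
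\end{proof}

\end{document}
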